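\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ddc}{dd^c}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[Mixed Ricci masses]{Nonnegative bisectional curvature, mixed Ricci masses, and the Yau--Yang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete noncompact K\"ahler $n$-manifold with nonnegative bisectional curvature, we show that the integral of $\Ric^k\wedge\omega^{n-k}$ over the ball of radius $r$ about a fixed point is $O(r^{2n-2k})$ for every $1\le k\le n$. This is the conjecture of Yau and Yang in all degrees. No strict positivity, curvature bound or volume growth is assumed. As a consequence, the rank of the Ricci form limits the growth of the fundamental group. The proof uses the K\"ahler--Ricci flow to dominate $r^{-2}\omega$ on each ball by a closed nonnegative form whose Monge--Amp\`ere mass is bounded independently of $r$.
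\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a complete noncompact K\"ahler $n$-manifold with nonnegative holomorphic bisectional curvature, written $BK\ge0$, and let $o\in X$. Refining a problem of Yau \cite{Yau} on the Cohn-Vossen inequality in higher dimensions, Yang \cite{Yang} asked whether the quantities
$$r^{2k-2n}\int_{B(o,r)}\Ric_\omega^k\wedge\omega^{n-k},\qquad 1\le k\le n,$$
stay bounded as $r\to\infty$.

Apart from the $U(n)$-invariant metrics studied in \cite{Yang}, the earlier results we know concern the two extreme degrees. The case $k=1$ follows from Petrunin's estimate \cite{Pet} if the sectional curvature is nonnegative, and from that of Jiang and Liu \cite{JL} if the volume growth is Euclidean. The case $k=n$ was proved by Liu \cite{L2} for Euclidean volume growth, and by Datar, Pingali and Seshadri for positive sectional curvature \cite{DPS1,DPS2} and then for $BK>0$ \cite{DPS3}. Here we answer the question in full.

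\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a complete noncompact K\"ahler $n$-manifold with $BK\ge0$, and let $o\in X$. There is a constant $C$ such that
$$\int_{B(o,r)}\Ric_\omega^k\wedge\omega^{n-k}\le Cr^{2n-2k}\qquad\text{for all }r>0\text{ and }1\le k\le n.$$
In particular $\int_X\Ric_\omega^n<\infty$.
\end{theorem}

Products with $\CC^{n-k}$ show that the exponent is optimal. The hypothesis cannot be replaced by $\Ric>0$, since Liu and Zhu \cite{LZ} have counterexamples whenever $3\le k\le n$. The Riemannian analogue of the case $k=1$ also fails under $\Ric>0$ \cite{HZ}.

The theorem has the following consequence, which extends the finiteness of $\pi_1(X)$ proved in \cite{DPS3} for $BK>0$.

\begin{theorem}\label{thm:pi1}
Let $X$ be as in Theorem \ref{thm:main}, and suppose that $\Ric_\omega$ has rank at least $k\ge1$ at some point. Then every finitely generated subgroup of $\pi_1(X)$ has polynomial growth of degree at most $2n-2k$. If $k=n$, then $\pi_1(X)$ is finite.
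\end{theorem}

To see this, lift the point to the universal cover. The form $\Ric^k\wedge\omega^{n-k}$ is positive on a small ball around the lift, and the translates of this ball are disjoint. By Theorem \ref{thm:main}, at most $C(1+r)^{2n-2k}$ deck transformations move the lift a distance at most $r$.

We now describe the proof of Theorem \ref{thm:main}. One reduces to the case where $X$ is simply connected and irreducible. The main idea is then to construct, for every $r\ge1$, a closed $(1,1)$-form $\theta_r\ge0$ on $X$ such that
\begin{equation}\label{eq:key}
\theta_r\ge c\,r^{-2}\omega\ \text{ on }B(o,r),\qquad \int_X(\Ric_\omega+\theta_r)^n\le C,
\end{equation}
with $c,C>0$ independent of $r$. This treats all degrees at once. The integral is estimated by the following comparison principle for plurisubharmonic (psh) functions. It is a variant of the B\'ezout estimates of \cite{DPS1,DPS2}, which go back to Chen and Zhu \cite{CZ2}. Call a psh function $w\not\equiv-\infty$ \emph{regular} if $e^w$ is continuous and $w$ is smooth on $\{w>-\infty\}$.

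\begin{prop}\label{prop:mass}
Let $X$ be as in Theorem \ref{thm:main}. If $\phi$ is a Lipschitz psh function, $w$ is a regular psh function, and $e^{w-\phi}\in L^1(X)$, then
$$\int_{\{w>-\infty\}}(\ddc w)^n\le\int_X(\ddc\phi)^n.$$
\end{prop}

The right-hand side is taken in the sense of Bedford and Taylor \cite{BT}. The use of Lipschitz weights for which it is finite is due to Datar, Pingali and Seshadri. They solve a Monge--Amp\`ere equation, and their gradient estimate needs $BK>0$. We use an envelope, which needs only $BK\ge0$.

\begin{theorem}\label{thm:MA}
Every $X$ as in Theorem \ref{thm:main} carries a nonconstant Lipschitz psh function $\phi\ge0$ such that $(\ddc\phi)^n$ has compact support.
\end{theorem}

The forms in \eqref{eq:key} are $\theta_r=(\omega-\omega_{2r^2})/(2r^2)$, where $\omega_t$ is the flow given by the next theorem. By a \emph{canonical pair} $(\sigma,\psi)$ we mean a holomorphic $n$-form $\sigma\not\equiv0$ and a Lipschitz psh function $\psi$ with $\log|\sigma|_\omega^2\le\psi$.

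\begin{theorem}\label{thm:flow}
Let $X$ be as in Theorem \ref{thm:main}, and suppose that $X$ carries a smooth Lipschitz strictly psh function. Then there is a smooth solution of $\partial_t\omega_t=-\Ric_{\omega_t}$ on $X\times[0,\infty)$, with $\omega_0=\omega$, having the following properties.
\begin{enumerate}
\item The function $(x,\xi,z)\mapsto|\xi|^2_{\omega_t}$, where $t=e^{z+\bar z}$, is psh on $T^*X\times\CC$. In particular $\omega_t$ has $BK\ge0$ and is nonincreasing in $t$.
\item For every canonical pair $(\sigma,\psi)$ and every $T>0$ there is a constant $C$ with
$$\frac1T\int_0^T\log\frac{\omega^n}{\omega_t^n}\,dt+4\log|\sigma|_\omega^2\le4\psi+C\quad\text{on }X.$$
\end{enumerate}
\end{theorem}

We do not need $\omega_t$ to be complete. Property (1) is a form of Cao's Harnack inequality \cite{Cao}, whose use to make the flow shrink at a definite rate goes back to Chau and Tam \cite{CT}. For $BK>0$, a global flow satisfying (1) is part of OpenAI's announced proof \cite{OAI} of Yau's uniformisation conjecture. There the flow is written as a scalar equation on $T^*X$, which is \eqref{eq:HQ} below, and (1) is obtained by minimising over holomorphic discs. We use the same equation but no result of \cite{OAI}. Our flow is built on shrinking balls, following Hochard \cite{Hoc}, Simon--Topping \cite{ST} and Lee--Tam \cite{LT}. The curvature estimates in those works rest on noncollapsing; ours, Proposition \ref{prop:improve}, rests on an approximate Ricci potential.

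\section{Lipschitz weights and their Monge--Amp\`ere masses}

From now on $X$ is connected, complete and noncompact, with $BK\ge0$. We write $\ddc=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr_\omega\ddc$, $S=\tr_\omega\Ric_\omega$ and $d_0=d(o,\cdot)$. The heat semigroup of $\Delta$ is $P_t$.

\subsection{Preliminary facts}
Busemann functions on $X$ are psh \cite{Wu}. We also use two results on heat flow.

\begin{enumerate}
\item[(H1)] If $u$ is Lipschitz and psh, then $P_tu$ is smooth and psh for $t>0$, with $\Lip(P_tu)\le\Lip(u)$ and
$$0\le P_tu-u\le C_n\Lip(u)\sqrt t,\qquad \ddc P_tu\le C_n\Lip(u)\,t^{-1/2}\omega.$$
If $X$ is simply connected, then for small $t>0$ the kernel of $\ddc P_tu$ is a parallel distribution. See \cite[Theorem 3.1]{NT1}, and \cite[Section 3.1]{DPS1} for the estimates.
\item[(H2)] If the average of $S$ over $B(o,R)$ is $o(R^2)$, then
$$\Big|\Ric_\omega+\ddc\int_0^tP_sS\,ds\Big|\le P_tS.$$
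The form on the left is the closed solution of the Hodge heat equation given by \cite[Theorem 4.1]{NT3}; see also the proof of Theorem 2.1 there.
\end{enumerate}

Let $\gamma:[0,1]\to X$ be a minimal geodesic from $x$ to $y$, and let $V_s$ be parallel along $\gamma$. Apply the second variation formula to the energy of $s\mapsto\exp_{\gamma(s)}(sV_s)$. The curvature terms for $V$ and $JV$ add up to a bisectional curvature. Hence $d(x,\cdot)^2$ has a smooth upper support $e$ at $y$ with
\begin{equation}\label{eq:hess}
\nabla^2e(V,V)+\nabla^2e(JV,JV)\le4|V|^2\quad\text{at }y.
\end{equation}
The second part of the next lemma is Liu's three circle theorem \cite{L1}, stated for psh functions.

\begin{lemma}\label{lem:basic}
Let $v$ be a regular psh function.
\begin{enumerate}
\item Let $\kappa$ be smooth and nondecreasing on $[0,\infty)$. If the supremum
$$\tilde v(x)=\sup_y\big(v(y)-\kappa(d(x,y)^2)\big)$$
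is attained for each $x$ and $\tilde v$ is continuous, then $\tilde v$ is psh.
\item For each $x$, the function $m(s)=\max_{\overline B(x,s)}v$ is convex in $\log s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y$ attain the supremum at $x$, and let $\gamma$ be as above. For $x'$ near $x$, let $V_s$ be the parallel field with $V_0=\exp_x^{-1}x'$. Denote by $y(x')$ and $e(x')$ the endpoint and the energy of $s\mapsto\exp_{\gamma(s)}V_s$. The variation formulas give $de=0$ and $\ddc e\le0$ at $x$. The Hessian of $v(y(x'))$ at $x$ is the parallel transport of $\nabla^2v(y)$, and parallel transport commutes with $J$. So $v(y(x'))-\kappa(e(x'))$ is a smooth lower support for $\tilde v$ at $x$ whose Levi form at $x$ is nonnegative. A continuous function with such a support at each point is psh.

(2) Suppose that $m$ rises above its chord over $[\log s_1,\log s_2]$. As $m$ is nondecreasing, the chord has positive slope. Perturb it, keeping the endpoints, to a function $h$ with $h'>0$ and $h''<0$ that $m$ still exceeds somewhere. Then $v-h(\log d(x,\cdot))$ has an interior maximum on the annulus, at a point $y$. By \eqref{eq:hess}, the Levi form of $h(\frac12\log e)$ at $y$ is negative in the radial complex direction. Hence so is that of $v$, which is impossible.
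\end{proof}

By (2) and (H1), a Lipschitz psh function that is bounded above is constant.

\subsection{Proof of Theorem \ref{thm:MA}}
Choose $a>0$ with $3a$ less than the injectivity radius at $o$, and put $Y=\overline B(o,a)$. Let $\beta(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$ for a ray $\gamma$ from $o$, and let $u=\max(\beta-a,0)$. This function is psh, $1$-Lipschitz, and zero on $Y$. For $j\ge1$ define
$$\cF_j=\{v\text{ Lipschitz and psh on }X:\ v\le0\text{ on }Y,\ v\le u+j\text{ on }X\},$$
and let $v_j=\sup\cF_j$ and $m_j=\sup_{\overline B(o,2a)}v_j$. Then $v_j\ge u$ and $m_j\ge a$.

We first bound $\Lip(v_j)$. Let $v\in\cF_j$. Comparison with a harmonic function on $B(o,2a)\setminus Y$ gives $v\le L_j\,d(\cdot,Y)$ on $B(o,2a)$, where $L_j=Cm_j\ge1$ and $C$ is independent of $j$. Consider
$$v^\ep(x)=\sup_y\Big(v(y)-\frac{d(x,y)^2}{2\ep}\Big)-\frac{L_j^2\ep}2.$$
This function is Lipschitz. It is psh by Lemma \ref{lem:basic}(1), since $v$ is the uniform limit of $P_tv$. It is at most $u+j$, because $u$ is $1$-Lipschitz and $L_j\ge1$.

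Now let $x\in Y$. The points $y\in B(o,2a)$ contribute at most $\sup_{d\ge0}(L_jd-d^2/2\ep)=L_j^2\ep/2$ to the supremum. The other points satisfy $d(x,y)\ge a$ and $v(y)\le d(x,y)+j$, so their contribution is negative once $\ep\le\ep_j$, with $\ep_j$ independent of $v$. Thus $v^\ep\in\cF_j$ for $\ep\le\ep_j$. Taking the supremum over $v$ gives
$$v_j(y)-v_j(x)\le\frac{d(x,y)^2}{2\ep}+\frac{L_j^2\ep}2\qquad(x,y\in X,\ \ep\le\ep_j).$$
For nearby points choose $\ep=d(x,y)/L_j$. It follows that $\Lip(v_j)\le L_j$, and so $v_j\in\cF_j$.

Next, $(\ddc v_j)^n=0$ on $O_j=\{v_j<u+j\}\setminus Y$. Indeed, let $B\Subset O_j$ be a coordinate ball so small that $\max_{\overline B}v_j<\min_{\overline B}(u+j)$. Suppose that $h$ is smooth and psh near $\overline B$, with $h<v_j$ on $\partial B$. Replacing $v_j$ by $\max(v_j,h)$ on $B$ gives a member of $\cF_j$, so $h\le v_j$ on $B$. The solution of the homogeneous Monge--Amp\`ere equation on $B$ with boundary values $v_j$ \cite{BT} is a uniform limit of such $h$. It therefore equals $v_j$.

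The functions $v_j/m_j$ are uniformly Lipschitz and vanish on $Y$. After passing to a subsequence, they converge locally uniformly to a Lipschitz psh function $\phi\ge0$. It vanishes on $Y$ and has maximum $1$ on $\overline B(o,2a)$, so it is nonconstant.

Suppose that some compact set meets $\{v_j=u+j\}$ for infinitely many $j$. For those $j$ we have $j\le Cm_j$, whence $v_j/m_j\le C(u+j)/j$. Then $\phi$ is bounded, and so constant, a contradiction. Hence each compact subset of $X\setminus Y$ lies in $O_j$ for large $j$. The Monge--Amp\`ere operator is continuous under locally uniform limits, so $(\ddc\phi)^n$ is supported in $Y$. \qed

\subsection{Proof of Proposition \ref{prop:mass}}
Let $\phi_t=P_t\phi$ for $0<t\le1$. The constants below are independent of $t$. On $X'=\{w>-\infty\}$ put
$$p=w-\phi_t,\qquad \beta=\ddc w+\ddc\phi_t=\ddc(p+2\phi_t),\qquad \pi=\sqrt{-1}\partial p\wedge\bar\partial p.$$
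We claim that for $\Omega=\beta^j\wedge\omega^{n-1-j}$, $0\le j\le n-1$,
\begin{equation}\label{eq:ind}
\int_{X'}e^p(\beta+\pi)\wedge\Omega\le C\int_{X'}e^p\,\omega\wedge\Omega.
\end{equation}
Take a smooth $\zeta$ with $0\le\zeta'\le1$ that equals $0$ near $-\infty$ and $1$ near $+\infty$, and set $G(s)=\zeta(s+m)e^s$. Then $0\le G\le G'\le2e^s$. Let $\chi$ be a compactly supported cutoff with $0\le\chi\le1$ and $|\nabla\chi|\le1$. Since $\chi^2G(p)$ has compact support in $X'$, integration by parts gives
\begin{align*}
\int\chi^2(G\beta+G'\pi)\wedge\Omega
&=-2\int\chi^2G'\sqrt{-1}\partial p\wedge\bar\partial\phi_t\wedge\Omega\\
&\qquad-2\int\chi G\sqrt{-1}\partial\chi\wedge\bar\partial(p+2\phi_t)\wedge\Omega\\
&\le\frac12\int\chi^2G'\pi\wedge\Omega+C\int_{X'} e^p\,\omega\wedge\Omega.
\end{align*}
The last step uses Cauchy--Schwarz and the bound on $\nabla\phi_t$. Letting $m\to\infty$ and $\chi\to1$ proves \eqref{eq:ind}. Since $e^p\le e^{w-\phi}\in L^1$, induction on $j$ yields
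\begin{equation}\label{eq:fin}
\int_{X'}e^p(\pi+\omega)\wedge\beta^{n-1}\le C.
\end{equation}

Let $\vartheta$ be smooth and convex, with $\vartheta(s)=0$ for $s\le-1$ and $\vartheta(s)=s$ for $s\ge1$. The function $u=\phi_t+\vartheta(p)$ is smooth on $X$. On $X'$ we have $\ddc u=\beta_1+\vartheta''\pi$, where
$$0\le\beta_1=\vartheta'\ddc w+(1-\vartheta')\ddc\phi_t\le\beta.$$
In particular $u$ is psh. Let $\chi_R$ be a cutoff equal to $1$ on $B(o,R)$ with $|\nabla\chi_R|\le C/R$. Using $\bar\partial p\wedge\pi=0$, we get
\begin{multline*}
\int\chi_R\big((\ddc u)^n-(\ddc\phi_t)^n\big)\\
=-\sum_{j=0}^{n-1}\int\vartheta'(p)\sqrt{-1}\partial\chi_R\wedge\bar\partial p\wedge\beta_1^j\wedge(\ddc\phi_t)^{n-1-j}.
\end{multline*}
As $\vartheta'(p)\le e^{p+1}$, this is at most $C/R$ by \eqref{eq:fin}. Therefore
$$\int_{\{w>\phi_t+1\}}\chi_R(\ddc w)^n\le\int\chi_R(\ddc\phi_t)^n+\frac CR.$$
Let $t\to0$ and then $R\to\infty$. Finally, apply the resulting inequality to $w+m$ and let $m\to\infty$. \qed

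\subsection{Canonical pairs}
The forms $\sigma$ below are those of Chen and Zhu \cite{CZ1}. The majorant $\psi$ lets us combine a pointwise bound with an integral one, even when unit balls collapse at infinity.

\begin{lemma}\label{lem:pair}
Let $u$ be a smooth Lipschitz strictly psh function and let $x_0\in X$. There are $q>0$ and a canonical pair $(\sigma,\psi)$ with $\sigma(x_0)\ne0$ and $e^{\psi-qu}\in L^1(X)$.
\end{lemma}

\begin{proof}
We may assume that $\Lip(u)\le1$. Let $z$ be coordinates centred at $x_0$ and $\chi$ a cutoff equal to $1$ near $x_0$. For large $q$ the weight $qu+n\chi\log|z|^2$ is strictly psh. The $L^2$ estimate for $\bar\partial$ on $(n,1)$-forms \cite[Chapter VIII]{Dem} corrects $\chi\,dz^1\wedge\dots\wedge dz^n$ to a holomorphic form $\sigma$ with $\sigma(x_0)\ne0$ and $F=|\sigma|^2e^{-qu}\in L^1(X)$.

The function $b=\log|\sigma|^2$ is a regular psh function, with $\ddc b=\Ric_\omega$ where $\sigma\neq0$. The mean value inequality \cite{LS} and volume doubling give
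\begin{equation}\label{eq:mv}
e^{b(y)-qu(y)}\le C\int_{B(y,1)}\frac{F(y')}{\Vol B(y',1)}\,dy'.
\end{equation}
By volume comparison, this implies $b\le qd_0+2n\log(2+d_0)+C$. So the supremum in
$$\psi(x)=q+1+\sup_y\Big(b(y)-(q+1)\sqrt{1+d(x,y)^2}\Big)$$
is attained. The function $\psi$ is Lipschitz, dominates $b$, and is psh by Lemma \ref{lem:basic}(1). By \eqref{eq:mv},
$$e^{\psi(x)-qu(x)}\le C\int_Xe^{-d(x,y')}\frac{F(y')}{\Vol B(y',1)}\,dy'.$$
This is integrable in $x$, because $\int_Xe^{-d(x,y')}dx\le C\Vol B(y',1)$.
\end{proof}

\section{A K\"ahler--Ricci flow with controlled potential}

In this section we prove Theorem \ref{thm:flow}. Fix $T\ge1$. We construct a flow on $B(o,R/2)\times[0,T]$, where $R$ is always assumed large in terms of $(X,\omega,o)$ and $T$. Constants $C,c>0$ are independent of $R$, $T$ and the number $t_*$ introduced below.

Along a flow, the operators, norms and curvatures are those of $\omega_t$. We write $\Box=\partial_t-\Delta$ and $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$. The notations $\Ric_\omega$ and $B(x,s)$ refer to the initial metric.

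\subsection{Preliminary constructions}
We begin with an approximate Ricci potential for $\omega$.

\begin{lemma}\label{lem:f0}
The function $f_0=-\int_0^{R^2}P_sS\,ds\le0$ is smooth and has the following properties.
\begin{enumerate}
\item For each canonical pair, $f_0\ge\log|\sigma|^2-CR$ on $B(o,2R)$, with $C$ depending on the pair.
\item $|\ddc f_0-\Ric_\omega|\le C/R$ on $B(o,2R)$.
\item $\max_{\overline B(x,s)}f_0\ge-CR\log(2R/s)$ for $x\in B(o,R)$ and $0<s\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=\log|\sigma|^2$. The function $P_t\psi-b$ is nonnegative and satisfies $(\partial_t-\Delta)(P_t\psi-b)=S$ wherever it is finite. Comparison with the Dirichlet solutions on an exhaustion of $X$ gives
$$\int_0^tP_sS\,ds\le P_t\psi-b\le C(1+d_0+\sqrt t)-b.$$
By Lemma \ref{lem:pair} the left side is locally bounded, hence smooth, and (1) follows.

Now fix a pair with $\sigma(o)\ne0$. For $x\in B(o,2R)$, the Li--Yau inequality \cite{LY} gives
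$$P_{R^2}S(x)\le\frac C{R^2}\int_{2R^2}^{3R^2}P_sS(o)\,ds\le\frac CR.$$
By the lower bound for the heat kernel, the average of $S$ over $B(o,R)$ is also at most $C/R$. So (H2) applies and proves (2).

For (3), let $m(s)=\max_{\overline B(x,s)}b$. Then $m(2R)\ge b(o)$ and $m(4R)\le CR$. Lemma \ref{lem:basic}(2) gives $m(s)\ge-CR\log(2R/s)$, and we conclude by (1).
\end{proof}

We need two local facts. In both, the balls mentioned are assumed to be relatively compact in a connected noncompact manifold.

\begin{enumerate}
\item[(E)] There is $c_0=c_0(n)\in(0,1)$ with the following property. Suppose that a K\"ahler metric has $|\Rm|\le K$ on the balls of radius $3K^{-1/2}$ about the points of a relatively compact domain $U$. Then it is the initial value of a K\"ahler--Ricci flow on $U\times[0,c_0/K]$ that stays within a factor $c_0^{-1}$ of it \cite[Lemma 5.1]{LT}. Moreover, if a flow stays uniformly equivalent to its initial metric, then it satisfies interior estimates of all orders up to the initial time, in terms of the equivalence constant and of bounds for the initial curvature and its derivatives \cite{SW}. No injectivity radius bound is involved, since one can work in local covering charts.
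\item[(G)] If $\Ric\ge-a^{-2}$ on the ball of radius $10a$ about $y$ and $h$ is smooth there, then
$$|\nabla h|(y)\le C_n\big(a^{-1}\sup|h|+a\sup|\Delta h|\big).$$
\end{enumerate}

To see (G), let $h_j$ be the harmonic function with the boundary values of $h$ on a smooth domain between the balls of radii $2^{-j-1}a$ and $2^{-j}a$. Laplacian comparison gives $|h-h_j|\le C4^{-j}a^2\sup|\Delta h|$. Apply the Cheng--Yau gradient estimate to $h_0$ and to each $h_{j+1}-h_j$, and sum, using $\nabla h_j(y)\to\nabla h(y)$.

\subsection{Flows on shrinking balls}
We shall solve
\begin{equation}\label{eq:system}
\partial_t\omega_t=-\Ric,\qquad\Box f=0,\qquad(\omega_t,f)|_{t=0}=(\omega,f_0).
\end{equation}
The construction involves a dimensional constant $\Lambda\ge1$, a dimensional constant $L$ chosen large after $\Lambda$, and a small $t_*\in(0,1]$ chosen after $R$. For $0\le t\le T$ put
$$K(t)=\Big(\frac R{t+t_*}\Big)^{7/4},\qquad\delta(t)=K(t)^{-9/20}.$$
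Set $t_0=0$ and $t_{k+1}=\min\{t_k+c_0/K(t_k),T\}$, stopping when $T$ is reached, and let
$$\varrho(t)=R-L\int_0^t\sqrt K\,ds-10\sum_{t_k<t}\delta(t_k).$$
For large $R$, whatever the value of $t_*$, we have
\begin{equation}\label{eq:K}
K\ge R,\qquad(t+t_*)K\ge R,\qquad|K'|\le2K^2/R,\qquad\varrho\ge\tfrac9{10}R.
\end{equation}
The last inequality holds because both terms subtracted from $R$ are at most $C\int_0^TK^{11/20}\le CR^{77/80}T^{3/80}$.

Define the \emph{depth} $D$ and the balls $U_j$ recursively by
$$D(x,t)=\varrho(t)-\rho_t(x),\quad\rho_t=\big(d_t^2+K(t)^{-1}\big)^{1/2},\quad U_j=\{D(\cdot,t_j)>9\delta(t_j)\}.$$
Here $d_t$ is the distance from $o$ in $(U_j,\omega_t)$ when $t_j<t\le t_{j+1}$. An \emph{admissible solution up to time $t_k$} is a smooth solution of \eqref{eq:system} on $\bigcup_{j<k}U_j\times[t_j,t_{j+1}]$ such that
\begin{equation}\label{eq:crude}
|\nabla^m\Rm|\le\Lambda K^{1+m/2}\ \ (0\le m\le4),\qquad|\nabla f|^2+|\ddc f|\le\Lambda K,\qquad f\le\Lambda.
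\end{equation}
Until Section \ref{sec:proofflow} we assume that such a solution is given. Our barrier is
$$E=\exp(-\sqrt K\,D).$$

\begin{lemma}\label{lem:barrier}
The sets $\{D(\cdot,t)\ge0\}$ are compact and decrease with $t$, and $D$ is nonincreasing in $t$ on them. At each point with $D>0$ and $t_j<t\le t_{j+1}$, the function $E$ has a smooth upper support $\bar E$, in space and backwards in time, such that at that point
\begin{equation}\label{eq:barrier}
|\nabla\bar E|\le C\sqrt KE,\qquad|\nabla^2\bar E|\le CKE,\qquad\partial_t\bar E\ge(L-C)KE.
\end{equation}
Here $C$ depends only on $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
Along a unit speed minimal geodesic $\gamma$ in $U_j$, second variation and \eqref{eq:crude} give $\int_\gamma\Ric(\dot\gamma,\dot\gamma)\le C\sqrt K$ \cite[Lemma 8.3]{Per}. Thus $\partial_t\rho_t\ge-C\sqrt K$ on relatively compact balls about $o$, and $\partial_tD\le0$ there if $L\ge C$. Just after $t_j$ the depth drops by $10\delta(t_j)$. By continuity in $t$, the set $\{D(\cdot,t)\ge0\}$ then stays in $\{D(\cdot,t_j)\ge10\delta(t_j)\}\Subset U_j$ until time $t_{j+1}$. This proves the first assertion.

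Fix $(x,t)$ and a minimal geodesic from $o$ to $x$. If $d_t(x)\ge K^{-1/2}$, vary its endpoint using parallel fields cut off to the last $K^{-1/2}$ of its length, and replace $d_t$ by the length of the varied curves. Otherwise use linearly growing parallel fields, and replace $d_t^2$ by the energy. In both cases keep the curves fixed as time varies. This gives an upper support $\bar\rho$ for $\rho_t$ with $|\nabla\bar\rho|\le C$, $|\nabla^2\bar\rho|\le C\sqrt K$ and $\partial_t\bar\rho\ge-C\sqrt K$. Put $\bar E=\exp(\sqrt K(\bar\rho-\varrho))$. The term $-(\sqrt K)'D$ in $\partial_t\log\bar E$ is nonnegative, so \eqref{eq:barrier} follows.
\end{proof}

Note that $E=1$ where $D=0$, and that $E$ only jumps upwards at the times $t_j$. So we may argue by a first point of contact on $\{D\ge0\}$ in the usual way. Note also that a condition $D\ge m\delta$, with $m>0$, passes from $(x,t)$ to $(x,s)$ for all $s\le t$.

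\subsection{Almost positivity}
Let $H(x,\xi,t)=|\xi|^2_{\omega_t}$. In canonical coordinates $(y^a)=(x^i,\xi_i)$ on $T^*X$, the Poisson bivector $\Pi$ has the constant components $\Pi^{x^i\xi_i}=-\Pi^{\xi_ix^i}=1$, the others being zero. For tensors of type $(1,1)$ define the symmetric bilinear form
$$Q(\sA,\sB)=\tfrac12\,\Pi^{ac}\,\overline{\Pi^{bd}}\,\sA_{a\bar b}\sB_{c\bar d}.$$
Over the centre of normal coordinates, the Levi matrix of $H$ is block diagonal, with blocks $R_{i\bar j}(\xi,\bar\xi)$ and $\delta_{ij}$. The first block is the curvature tensor evaluated on $\xi,\bar\xi$ in its last two slots. Hence
\begin{equation}\label{eq:HQ}
\partial_tH=\Ric(\xi,\bar\xi)=Q(\partial\bar\partial H,\partial\bar\partial H).
\end{equation}
For each $z\in\CC$, the function $\cH(x,\xi,z,t)=H(x,e^z\xi,te^{z+\bar z})$ solves the same equation. Let $Z$ be its Levi form in $(x,\xi,z)$ at $z=0$; this depends only on derivatives of $H$ at time $t$. For $\xi\ne0$ we compare $Z$ with the Hermitian form
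$$\Gamma(V,a)=|V^{\rm ver}|^2+H\big(K|V^{\rm hor}|^2+(1+Kt)^2|a|^2\big),$$
where $(V,a)\in T^{1,0}(T^*X)\oplus\CC$ and $V$ is split by the connection of $\omega_t$. The next lemma is a local version of the theorems of Bando \cite{Ban}, Mok \cite{Mok} and Cao \cite{Cao}.

\begin{lemma}\label{lem:Z}
On $\{D\ge0\}$ we have $Z\ge-C_1E\,\Gamma$, with $C_1=C_1(n,\Lambda)$. Consequently the bisectional curvatures of $\omega_t$ are at least $-CKE$, and
\begin{equation}\label{eq:logconvex}
(t\partial_t)^2\log H\ge-C(1+Kt)^2E.
\end{equation}
\end{lemma}

\begin{proof}
Both $Z$ and $\Gamma$ scale in the same way under dilation of $\xi$. At a given point and time, rescale the flow parabolically so that $K=1$. Then normalise $H=1$, use K\"ahler normal coordinates of high order, and replace $z$ by its multiple by the value of $1+Kt$. Now $\Gamma$ is the identity matrix at the point, and a $z$-derivative costs at most one time derivative with a bounded coefficient. By \eqref{eq:K} and \eqref{eq:crude}, the following are bounded at the point in terms of $n$ and $\Lambda$: the derivatives of $\cH$ in $(y,z)$ of order at most four that involve $z,\bar z$ at most twice; the first two $y$-derivatives of $\Gamma$; and $\partial_t\Gamma$. In particular we can choose $C_1$ with $Z+C_1\Gamma>0$.

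At $t=0$ we have $Z\ge0$, since $BK\ge0$ means that $H(\cdot,\cdot,0)$ is psh. So if $Z+C_1E\Gamma$ is not always positive definite, it first acquires a unit null vector $v$ at a point with $D>0$ and $t>0$. Normalise there as above, and extend $v$ with constant coefficients. The form $Z'=Z+C_1\bar E\Gamma$ is nonnegative nearby at this and earlier times. Thus $\partial_tZ'(v,\bar v)\le0$.

Let $a,b$ range over the coordinates of $T^*X$, and put
$$\sA_{a\bar b}=Z_{a\bar b},\qquad\sB_{a\bar b}=\partial_aZ_{v\bar b},\qquad\sP_{a\bar b}=\partial_a\partial_{\bar b}Z_{v\bar v}.$$
Applying $\partial_v\partial_{\bar v}$ to equation \eqref{eq:HQ} for $\cH$ gives
$$\partial_tZ(v,\bar v)=2Q(\sP,\sA)+2Q(\sB,\sB^*),$$
where $\sB^*$ is the conjugate transpose. Define $\sA',\sB',\sP'$ in the same way from $Z'$. By \eqref{eq:barrier}, they differ from $\sA,\sB,\sP$ by $O(E)$.

Let $y_0$ be our point. For any complex matrix $M$, the value of $Z'_y$ on $v+M(y-y_0)$ has a local minimum at $y=y_0$. Its Levi form there is nonnegative. As $M$ is arbitrary, this says that
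$$\sP'(U,\bar U)+2\operatorname{Re}\sB'(U,\bar V)+\sA'(V,\bar V)\ge0\qquad\text{for all }U,V.$$
Write this form as $\sum_m|p_m(U)+q_m(V)|^2$, and let $\pi_{ml}=\Pi(p_m,q_l)$. Since $\Pi$ is antisymmetric,
$$2Q(\sP',\sA')+2Q(\sB',\sB'^*)=\sum_{m,l}\big(|\pi_{ml}|^2-\pi_{ml}\overline{\pi_{lm}}\big)=\frac12\sum_{m,l}|\pi_{ml}-\pi_{lm}|^2\ge0.$$
Therefore $\partial_tZ'(v,\bar v)\ge C_1(L-C)E-CE$, with $C$ independent of $L$. This is positive for large $L$, a contradiction.

Evaluating $Z$ on horizontal vectors gives the bound on the bisectional curvature. For \eqref{eq:logconvex}, put $h(\tau)=H(x,\xi,e^\tau)$ and $\zeta=-h'/h$ at $\tau=\log t$, so that $|\zeta|\le CKt$. Along the curve $z\mapsto(x,(1+\zeta z)e^{-z}\xi,z)$ we have $\cH=|1+\zeta z|^2h(\tau+z+\bar z)$. The Levi form of this function at $z=0$ is $h\,(\log h)''$.
\end{proof}

Next we show that $f$ remains an approximate Ricci potential. The quantity $W$ below is modelled on $S+|\nabla f|^2$, which is used in \cite{NT2} when $f$ is an exact potential.

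\begin{lemma}\label{lem:f}
On $\{D\ge0\}$ we have $f\le2\Lambda E$ and
\begin{equation}\label{eq:eta}
\pm(\ddc f-\Ric)\le\frac{\omega_t+t\Ric}{2T}+C_2KE\,\omega_t.
\end{equation}
Moreover, $W=S+8|\nabla f|^2$ satisfies $\Box W\le C(1+K^2E)$. The constants depend only on $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
The function $f-2\Lambda E$ is negative at $t=0$ and where $D=0$. Since $\Box\bar E>0$, it stays negative.

Let $\Theta=(\omega_t+t\Ric)/2T\mp(\ddc f-\Ric)$. Each of the closed forms $\ddc f$, $\Ric$ and $\omega_t+t\Ric$ solves $\partial_t\Theta=\ddc\tr\Theta$. By the Bochner formula, this equation reads
$$\partial_t\Theta_{i\bar j}=\Delta\Theta_{i\bar j}+R_{i\bar jk\bar l}\Theta_{l\bar k}-\tfrac12\big(\Ric_{i\bar k}\Theta_{k\bar j}+\Theta_{i\bar k}\Ric_{k\bar j}\big)$$
in a unitary frame. The zeroth order part annihilates $\omega_t$.

By Lemma \ref{lem:f0}(2) and \eqref{eq:crude}, the form $\Theta'=\Theta+C_2KE\omega_t$ is positive at $t=0$ and where $D=0$, for a suitable $C_2$. Suppose that it has a first unit null vector $e$, and replace $E$ by $\bar E$. Then $(\partial_t-\Delta)\Theta'(e,\bar e)\le0$. In a frame diagonalising $\Theta'$, the zeroth order term at $(e,\bar e)$ is $\sum_kR_{e\bar ek\bar k}\Theta'_{k\bar k}$. This is at least $-CK^2E$, by Lemma \ref{lem:Z} and $0\le\Theta'\le CK\omega_t$. Hence
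$$(\partial_t-\Delta)\Theta'(e,\bar e)\ge C_2(L-C)K^2E-CK^2E>0$$
for large $L$. This contradiction proves \eqref{eq:eta}.

For Hermitian matrices, $-\sA\le\sB\le\sA$ implies $|\sB|\le|\sA|$. So \eqref{eq:eta} and $t\le T$ give $|\Ric|\le2|\ddc f|+C(1+KE)$. The last assertion now follows from $\Box S=|\Ric|^2$ and $\Box|\nabla f|^2\le-|\ddc f|^2$.
\end{proof}

Where $D\ge\delta$ we have $E\le\exp(-K^{1/20})$, and $K\ge R\ge T$. So on $\{D\ge\delta\}$ the last two lemmas give
\begin{equation}\label{eq:deep}
\begin{gathered}
\Ric\ge-R^{-10}\omega_t,\qquad|\Rm|\le C(S+1),\qquad(t\partial_t)^2\log H\ge-1,\\
\tfrac12\Ric-\omega_t\le\ddc f\le\tfrac32\Ric+\omega_t,\\
\omega_t\le2\omega_s\ \ (s\le t),\qquad f_0-2nt\le f\le1.
\end{gathered}
\end{equation}
The bound on $|\Rm|$ holds because a K\"ahler curvature tensor with $BK\ge0$ is controlled by its scalar curvature. The comparison of metrics and the lower bound on $f$ come from integrating in time. We also have
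\begin{equation}\label{eq:fbound}
|f|\le CR\log K\qquad\text{on }\{D\ge2\delta\}.
\end{equation}
Indeed, if $D(x,t)\ge2\delta$, then $x\in B(o,R)$, and $\omega_t\le2\omega$ shows that $\overline B(x,K^{-1/2})$ lies in $\{D(\cdot,t)\ge\delta\}$. By \eqref{eq:crude}, the oscillation of $f(\cdot,t)$ on this ball is at most $C$. Now use $f\ge f_0-2nt$ and Lemma \ref{lem:f0}(3).

\subsection{The curvature estimate}
We now improve \eqref{eq:crude} away from the boundary. The Harnack inequality bounds the curvature only at times well before $t$. We convert that bound into a gradient bound for $f$, which the maximum principle for $W$ carries forward to time $t$.

\begin{prop}\label{prop:improve}
If $t\ge t_*$ and $D(x,t)\ge\delta(t)$, then at $(x,t)$
\begin{equation}\label{eq:good}
|\Rm|+|\nabla f|^2\le K,\qquad f\le1.
\end{equation}
\end{prop}

\begin{proof}
The bound on $f$ is in \eqref{eq:deep}. Write $s=t/4$, $k=K(t)$ and $\al=Rk^{1/14}$. On $[s,t]$ the function $K$ is comparable to $k$. Since $t\ge t_*$, the ratio $R/t$ is comparable to $k^{4/7}$. Thus
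\begin{equation}\label{eq:alpha}
tk\ge R/2,\qquad1\le\al/t\le Ck^{9/14},\qquad\sqrt{\al t}\le Ctk^{9/28}.
\end{equation}

\emph{Step 1: a backward cone.} For $s\le t'\le t$ put
$$D_*(y,t')=\varrho(t)+L\int_{t'}^t\sqrt K-\rho_{t'}(y),\qquad E_*=\exp(-\sqrt K\,D_*).$$
Then $D_*\le D$, with equality at time $t$. On $\{D_*\ge0\}$ we have $E_*\ge E$, and Lemma \ref{lem:barrier} holds for $D_*$ and $E_*$ with the same proof. Let $\Omega=\{D_*(\cdot,s)\ge-t\sqrt k\}$, which is an $\omega_s$-ball about $o$. We claim that
\begin{equation}\label{eq:Omega}
D\ge2\delta\qquad\text{on }\Omega\times[0,3t/4].
\end{equation}
On $\Omega$ we have $\rho_s\le\varrho(t)+Ct\sqrt k$. At least $ctk$ of the times $t_j$ lie in $[3t/4,t)$, so
$$\varrho(3t/4)\ge\varrho(t)+ctk^{11/20}.$$
As long as $\Omega$ stays in $\{D\ge\delta\}$, lengths in $\Omega$ grow after time $s$ by a factor of at most $\exp(tR^{-10})$. So $\rho_{t'}\le\rho_s+t+k^{-1/2}$ there. For large $R$, each of $t\sqrt k$, $t$, $k^{-1/2}$ and $\delta(t)$ is negligible compared with $tk^{11/20}$. The claim follows by a continuity argument.

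\emph{Step 2: curvature at earlier times.} By \eqref{eq:fbound} and \eqref{eq:Omega}, $|f|\le C\al$ on $\Omega\times[s,3t/4]$. By \eqref{eq:deep}, $S\le2\partial_tf+2n$ there, so $\int_s^{3t/4}S\le C\al$. Also $-1\le\partial_t\log H\le S+1$. For $s\le t'\le t/2$, the inequality $(t\partial_t)^2\log H\ge-1$ therefore gives
$$t'\,\frac{\Ric(\xi,\bar\xi)}{H}\Big|_{t'}\le C\log\frac{H(y,\xi,3t/4)}{H(y,\xi,t')}+C(1+t)\le C\al.$$
Using \eqref{eq:deep} again, we obtain
\begin{equation}\label{eq:early}
|S|+|\Delta f|\le C\al/t\qquad\text{on }\Omega\times[s,t/2].
\end{equation}

\emph{Step 3: the gradient of $f$ at time $s$.} Let $\tau=t\al^{-1/2}$, so that $\tau\le\min(1,t/4)$, and define
$$h=\frac1\tau\int_s^{s+\tau}f(\cdot,t')\,dt'.$$
The integral of $\Ric$ over $[s,s+\tau]$ is $\omega_s-\omega_{s+\tau}\le\omega_s$. So \eqref{eq:deep} gives $-C\omega_s\le\ddc h\le C\tau^{-1}\omega_s$ on $\Omega$. Combining this with \eqref{eq:early}, we have on $\Omega$, with respect to $\omega_s$,
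$$|h|\le C\al,\quad|\Delta h|\le\frac C\tau,\quad|f(\cdot,s)-h|\le C\sqrt\al,\quad|\Delta(f(\cdot,s)-h)|\le\frac{C\sqrt\al}\tau.$$
By \eqref{eq:alpha}, $\Omega$ contains the $\omega_s$-ball of radius $10\sqrt{\al\tau}$ about any point of $\{D_*(\cdot,s)\ge0\}$. Apply (G) to $h$ with $a=\sqrt{\al\tau}$, and to $f(\cdot,s)-h$ with $a=\sqrt\tau$. Both gradients are at most $C\sqrt{\al/\tau}$. Together with \eqref{eq:early}, this gives
$$W(\cdot,s)\le C\al^{3/2}/t\qquad\text{on }\{D_*(\cdot,s)\ge0\}.$$

\emph{Step 4: from time $s$ to time $t$.} By \eqref{eq:crude}, $W<C_3K$ for some $C_3=C_3(n,\Lambda)$. In the support sense, $\Box(KE_*)\ge(L-C)K^2E_*$. So Lemma \ref{lem:f} and the maximum principle on $\{D_*\ge0\}$ yield
$$W\le C\al^{3/2}/t+Ct'+C_3KE_*\qquad(s\le t'\le t).$$
At $(x,t)$ the last term is at most $1$. Hence, by \eqref{eq:deep} and \eqref{eq:alpha},
$$|\Rm|+|\nabla f|^2\le C\sqrt t\,(\al/t)^{3/2}\le C\sqrt T\,k^{27/28}.$$
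Since $k\ge R$, this is at most $k$ when $R$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}\label{sec:proofflow}
We first close the induction.

\begin{lemma}\label{lem:exist}
For large $R$ and a suitable $t_*$, there is an admissible solution up to time $T$. It satisfies $D\ge\delta$ on $\overline B(o,R/2)\times[0,T]$.
\end{lemma}

\begin{proof}
By (E) and linear parabolic theory, \eqref{eq:system} has a smooth solution on $B(o,2R)$ for a short time. On $[0,2t_*]$ we have $K\ge(R/3t_*)^{7/4}$. So for small $t_*$, this solution satisfies \eqref{eq:crude} and \eqref{eq:good} on $B(o,R)\times[0,2t_*]$. We use it for all steps $[t_k,t_{k+1}]$ with $t_k\le t_*$.

Suppose that an admissible solution is given up to a time $t_k\in(t_*,T)$. Put $K=K(t_k)$ and $\Omega_m=\{D(\cdot,t_k)>m\delta(t_k)\}$. The boundaries of consecutive sets $\Omega_m$ are at distance at least $\delta(t_k)\gg K^{-1/2}$. By Proposition \ref{prop:improve} and the choice of $t_*$, \eqref{eq:good} holds on $\Omega_1\times[t_k-K^{-1},t_k]$. Shi's local estimates \cite{Shi} and interior estimates for $df$ then give
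\begin{equation}\label{eq:higher}
|\nabla^m\Rm|\le C(n,m)K^{1+m/2},\qquad|\nabla^{m+1}f|\le C(n,m)K^{(m+1)/2}
\end{equation}
on $\Omega_2$ at time $t_k$, for all $m\ge0$.

By (E), the flow continues on $\Omega_3\times[t_k,t_{k+1}]$, and the curvature bounds in \eqref{eq:higher} persist on $\Omega_4$ with new dimensional constants. Choose a smooth domain between $\overline{\Omega}_5$ and $\Omega_4$, and a cutoff $\chi$ compactly supported in it with $\chi=1$ on $\Omega_5$. On this domain solve $\Box u=\chi\,\Delta_{\omega_t}f(\cdot,t_k)$ with zero initial and boundary values. Then $|u|\le C(n)$, and $f(\cdot,t_k)+u$ continues $f$ on $\Omega_5$. Interior Schauder estimates give \eqref{eq:higher} for it on $\Omega_6$.

The continued solution is smooth across $t_k$, because the equations determine all time derivatives there. This proves \eqref{eq:crude} on $U_k=\Omega_9$ up to time $t_{k+1}$. The constant obtained depends only on $n$, since we started from \eqref{eq:good}. We take it as $\Lambda$, and the induction is complete.

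The last assertion follows by continuity from $\omega_t\le2\omega$ on $\{D\ge\delta\}$ and $\varrho\ge\frac9{10}R$.
\end{proof}

It remains to bound the volume form from below independently of $R$. Fix a canonical pair $(\sigma,\psi)$ and $0<T_1\le T$. Let $b=\log|\sigma|_\omega^2$ and $v=\log(\omega^n/\omega_t^n)=\int_0^tS$. By \eqref{eq:deep} and Lemma \ref{lem:f0}(1),
\begin{equation}\label{eq:v}
-1\le v\le2(f-f_0)+2nt\le CR-2b\qquad\text{on }\overline B(o,R/2)\times[0,T].
\end{equation}
The flow equation gives
\begin{equation}\label{eq:potential}
\omega_t=\omega-t\Ric_\omega-\ddc\int_0^tv,\qquad\Box v=\tr_{\omega_t}\Ric_\omega.
\end{equation}
By (H1), we can choose $\psi_1=P_s\psi$ with $4T_1\ddc\psi_1\le\omega/2$, where $s$ depends only on $T_1$ and $\psi$. For $0\le t\le T_1$ set
$$w=(2T_1-t)v+\int_0^tv-nt+4T_1(b-\psi_1).$$
Where $\sigma\ne0$, \eqref{eq:potential} and $\Ric_\omega\ge0$ give
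$$\Box w=\tr_{\omega_t}\big(-2T_1\Ric_\omega-\omega+4T_1\ddc\psi_1\big)\le-\tfrac12\tr_{\omega_t}\omega.$$
We have $w\le0$ at $t=0$ and $w=-\infty$ where $\sigma=0$. By \eqref{eq:v}, $w\le CT_1R$ where $d_0=R/2$. Put $\lambda=4CT_1/R$. By \eqref{eq:hess}, $w-\lambda d_0^2$ has no interior maximum once $\lambda$ is small. Hence, for large $R$,
\begin{equation}\label{eq:w}
w\le\frac{4CT_1}R\,d_0^2\qquad\text{on }B(o,R/2)\times[0,T_1].
\end{equation}

Now take $T=j$ and $R=R_j$ large, and let $j\to\infty$. By Lemma \ref{lem:pair}, each compact set is covered by finitely many sets $\{\sigma\ne0\}$. So \eqref{eq:w} bounds $v$ from above on compact subsets of $X\times[0,\infty)$, uniformly in $j$. Since $\omega_t\le2\omega$, the metrics $\omega_t$ are uniformly equivalent to $\omega$ there. By the interior estimates in (E), a subsequence converges smoothly on compact sets to a flow on $X\times[0,\infty)$.

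The error $E\Gamma$ in Lemma \ref{lem:Z} tends to zero, so the limit has $Z\ge0$ at all times. This is (1). By \eqref{eq:w}, the limit also satisfies $w\le0$. Evaluating at $t=T_1$, and using $v\ge0$ and $\psi_1\le\psi+C$, gives (2). \qed

\section{Bounds for the mixed Ricci masses}

\subsection{The irreducible case}

\begin{prop}\label{prop:key}
Let $X$ be as in Theorem \ref{thm:main}, and suppose that it is simply connected and irreducible as a Riemannian manifold. Then there are smooth closed forms $\theta_r\ge0$, $r\ge1$, satisfying \eqref{eq:key}.
\end{prop}

\begin{proof}
Let $\phi$ be given by Theorem \ref{thm:MA}. For small $s>0$, the function $u=P_s\phi$ is nonnegative and nonconstant. By Yau's Liouville theorem it is not harmonic. By (H1) and irreducibility it is therefore strictly psh. So Theorem \ref{thm:flow} provides a flow $\omega_t$. Put
$$T=2r^2,\qquad\theta_r=\frac{\omega-\omega_T}T\ge0.$$

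\emph{The mass bound.} Since $u-\phi$ is bounded, Lemma \ref{lem:pair} gives $q>0$ and a canonical pair $(\sigma,\psi)$ with $e^{\psi-q\phi}\in L^1(X)$. These do not depend on $r$. Consider
$$w=\log|\sigma|_\omega^2+\frac1{4T}\int_0^T\log\frac{\omega^n}{\omega_t^n}\,dt.$$
By \eqref{eq:potential}, $4\ddc w=3\Ric_\omega+\theta_r$ where $\sigma\ne0$. Thus $w$ is a regular psh function. Theorem \ref{thm:flow}(2) shows that $w-\psi$ is bounded above, so $e^{w-q\phi}\in L^1(X)$. Proposition \ref{prop:mass} gives
$$\int_X(\Ric_\omega+\theta_r)^n\le(4q)^n\int_X(\ddc\phi)^n.$$
The right-hand side is finite and independent of $r$.

\emph{The lower bound.} We first show that $\Ric_{\omega_t}>0$ for small $t>0$. In an evolving unitary frame, $\Box\Ric_{i\bar j}=R_{i\bar jk\bar l}\Ric_{l\bar k}$, and the right side is nonnegative. Hamilton's strong maximum principle \cite[Lemma 8.2]{Ham}, whose proof is local, shows that on some interval $(0,\ep)$ the kernel of $\Ric_{\omega_t}$ is a parallel distribution independent of $t$. Letting $t\to0$, we see that it is parallel for $\omega$. It is not all of $TX$, for then $\omega$ would be flat. By irreducibility it is zero. Fix $\tau\in(0,1/2]$ with $\Ric_{\omega_\tau}>0$.

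As before let $H(x,\xi,t)=|\xi|^2_{\omega_t}$. For $\xi\ne0$ put
$$N(x,\xi,z)=\log H(x,\xi,e^{z+\bar z}),\qquad p=t\partial_t\log H=\frac{t\Ric_{\omega_t}(\xi,\bar\xi)}H\ge0.$$
By Theorem \ref{thm:flow}(1) and homogeneity in $\xi$, the function $|e^F|^2e^N$ is psh for every local holomorphic function $F$. Hence $N$ is psh.

Let $x(t)$ be a path whose velocity has $(1,0)$-part $V$. Let $\xi(t)\ne0$ be a covector field along it whose $\omega_t$-covariant derivative vanishes at each time $t$. At a given time, extend $\xi(t)$ to a local holomorphic $1$-form with $\nabla\xi=0$ at $x(t)$, and restrict $N$ and $p$ to its graph. At $x(t)$ we then have
$$N_{z\bar z}=t\partial_tp,\qquad N_{V\bar z}=Vp,\qquad N_{V\bar V}=\frac{R(V,\bar V,\xi,\bar\xi)}H\le|V|_{\omega_t}^2\,\frac pt.$$
Since $N$ is psh, $\partial_tp\ge0$ and $|Vp|^2\le|V|^2_{\omega_t}\,p\,\partial_tp$. So along the path
$$\frac{dp}{dt}=\partial_tp+2\operatorname{Re}Vp\ge-|V|^2_{\omega_t}\,p\ge-|V|^2_\omega\,p.$$

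Let $x\in B(o,r)$ and $r^2\le t\le2r^2$. Join $(o,\tau)$ to $(x,t)$ by a minimal $\omega$-geodesic traversed at constant speed. Then $\int|V|_\omega^2\le Cr^2/(t-\tau)\le C$. Every covector at $x$ is the endpoint of a field $\xi$ as above. Therefore
$$p(x,\xi,t)\ge e^{-C}\min_{\xi'\neq0}p(o,\xi',\tau)=:c_1>0,$$
with $c_1$ independent of $r$. Integrating in $\log t$ gives $\omega_{2r^2}\le2^{-c_1}\omega_{r^2}\le2^{-c_1}\omega$ on $B(o,r)$. Thus
\[
\theta_r\ge\frac{1-2^{-c_1}}{2r^2}\,\omega\qquad\text{on }B(o,r).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For $r\le1$ the integral is $O(r^{2n})$, so assume $r\ge1$. A ball in the universal cover maps onto the ball of the same radius in $X$, and the integrand is nonnegative. We may therefore assume that $X$ is simply connected. By the de Rham decomposition, $X$ is then a product of a flat $\CC^l$ and of simply connected irreducible K\"ahler manifolds with $BK\ge0$.

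Each factor $(Y,\omega_Y)$, of dimension $m$ and with base point $y$, satisfies
\begin{equation}\label{eq:factor}
\int_{B(y,r)}\Ric_Y^j\wedge\omega_Y^{m-j}\le Cr^{2m-2j}\qquad(0\le j\le m,\ r\ge1).
\end{equation}
This is clear if $Y$ is flat or compact. Otherwise Proposition \ref{prop:key} applies, and the integral is at most
$$(r^2/c)^{m-j}\int_Y\Ric_Y^j\wedge\theta_r^{m-j}\le(r^2/c)^{m-j}\int_Y(\Ric_Y+\theta_r)^m\le Cr^{2m-2j}.$$

Finally, $\Ric_\omega^k\wedge\omega^{n-k}$ is a linear combination, with positive constant coefficients, of products of the forms in \eqref{eq:factor} in which the exponents $j$ add up to $k$. The ball $B(o,r)$ lies in the product of the balls of radius $r$ in the factors. The theorem follows from Fubini's theorem. \qed

\end{document}
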